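# Exact rates for Bayesian forests: BART is minimax up to smoothness $d$, and no further

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bayesian ensembles of independent piecewise-constant trees were known to be minimax on Hölder classes only up to Lipschitz smoothness. We determine their rates beyond that point, for BART and for averages of optional Pólya trees, up to logarithmic factors. For every dimension $d$, anisotropic Hölder class and fixed number of trees, the exact posterior contraction exponent is the value of a covering problem. With $(\log n)^{d+1}$ trees, the ordinary posterior is adaptively minimax whenever the harmonic mean smoothness is at most $d$. This threshold is sharp: with no number of trees does BART contract faster than $n^{-1/3}$ at any nonconstant smooth function.

## 1. Introduction

How much does a forest gain over a tree? We answer this for Bayesian additive regression trees (BART) [1] and for forests of optional Pólya trees [2].

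**Previous results.**

- BART-type priors are near-minimax on Hölder classes with exponents at most 1, including sparse, additive and anisotropic classes [3, 4, 5]. Jeong and Ročková [5] stop there on the ground that "step function estimators cannot be optimal in classes smoother than Lipschitz."
- Higher smoothness has been reached with other methods: soft splits [6], shifted copies of one tree in dimension one [7], and purely random or Mondrian forests [8, 9, 10].
- Liu and Ma [11] reach anisotropic exponents up to 2 for densities, under a boundary condition. They use shifted, shape-constrained trees, sample splitting and a Gibbs posterior, and argue that the likelihood is inadequate for ensembles. They leave open a lower bound for the unconstrained optional Pólya tree, and uncertainty quantification for ensembles.
- On classes with mixed first derivatives, the rate $n^{-1/3}$ is attained by variation-constrained least squares [12, 13] and by ridge regression on about $n^{1/3}$ random trees [14]. These results do not concern the BART posterior.
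- Lower bounds are known for single trees [11, 15], and for BART with a fixed number of trees at a function of smoothness less than 1 [16].

**What is new.** We use hard splits, independent trees and the ordinary likelihood, with no boundary condition. On the isotropic class of smoothness $\alpha$, our results read as follows, up to logarithms.

| Number of trees | Worst-case contraction rate | Minimax exactly when |
|---|---|---|
| $1$ | $n^{-a/(2a+d)}$, $a=\min(\alpha,1)$ | $\alpha\le1$ |
| fixed $T$ | $n^{-\gamma_T/(2\gamma_T+1)}$, with $\gamma_T$ defined below | $\alpha\le1$ |
| $\lceil(\log n)^{d+1}\rceil$ | $n^{-a/(2a+d)}$, $a=\min(\alpha,d)$ | $\alpha\le d$ |

For BART, no sequence $T_n$ improves on the last row. In dimension 2, the exact rate with $T$ trees is $n^{-T/(3T+1)}$ at every smooth non-additive function. In dimension 5, the default $T=200$ gives at least the rate $n^{-3/11}$ at smooth functions, where the Lipschitz theory gives $n^{-1/7}$.

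The lower bounds concern contraction of the posterior distribution. They do not exclude a faster posterior mean.

**Methods.** Trees with different aspect ratios can share out a sparse grid. Sparse grids and hyperbolic Haar approximation are classical [17, 18], and Lemma 7 is an estimate of that type. Combining a bound on the number of leaves with an approximation lower bound follows [11, 15, 16]. The main new arguments are a lower bound that detects the number of trees (Section 5), and a determinant bound on posterior spread that holds for any number of trees (Section 7).

## 2. Setting and results

Let $\Omega=[0,1)^d$, with $d$ fixed. Write $|u|=\sum_l u_l$ for $u\in[0,\infty)^d$. Inequalities between vectors are coordinatewise. Positive constants $c,C$ may change from line to line.

### Priors

A tree recursively partitions $\Omega$ into half-open boxes. A node of depth $k$ is split with probability $\pi_k$, along a uniformly chosen coordinate. We assume
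$$e^{-C(k+1)}\le\pi_k<1,\qquad \limsup_k\pi_k<1/2 .$$
This includes the default $\pi_k=0.95(1+k)^{-2}$ of [1] and the geometric choices of [4, 11]. A forest has $T$ independent trees, and $K$ denotes its total number of leaves.

**(R) BART.** We observe $n$ i.i.d. pairs with $Y\mid X\sim N(f_0(X),\sigma_0^2)$. The density of $X$ on $\Omega$ is bounded above and away from zero. Each cut is uniform on the chosen side of its node. Leaf values are independent $N(0,\tau^2/T)$, and $f$ is the sum of the trees. The variance $\sigma^2$ has an independent inverse gamma prior.

**(D) Density forest.** We observe $n$ i.i.d. points from a density $f_0\ge\kappa$, where $\kappa\in(0,1)$. Cuts are at midpoints. At each split the mass is divided by an independent $\mathrm{Beta}(a_0,a_0)$ variable, and mass is uniform within leaves. The density $f$ is the average of the $T$ tree densities.

Let $\Pi$ be the prior and $\Pi_n$ the posterior. Let $p_\theta$ and $p_0$ be the densities of one observation under the parameter $\theta$ and under the truth. The loss is the Hellinger distance $h=\|\sqrt{p_\theta}-\sqrt{p_0}\|_2$. In both models, for bounded $f_0$,
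$$h^2\ge c\int_\Omega\min(|f-f_0|,1)^2. \tag{1}$$
In (R), small $h$ also forces $\sigma\in[\sigma_0/2,2\sigma_0]$. Both facts for (R) follow from the formula for the Hellinger affinity of two normal laws.

Limits of posterior probabilities are in probability under the truth. The rate is *at most* $\varepsilon_n$ if $\Pi_n(h>\varepsilon_n(\log n)^C)\to0$ for some $C$. It is *exactly* $\varepsilon_n$ if also $\Pi_n(h\le\varepsilon_n(\log n)^{-C})\to0$ for some $C$.

### Smoothness and the covering exponent

For $\alpha\in(0,\infty)^d$ and $L>1$, let $\mathcal C^\alpha(L)$ be the class of continuous functions on $[0,1]^d$ with the following property. On each line in direction $l$, the derivatives of orders $0,\dots,r_l=\lceil\alpha_l\rceil-1$ are bounded by $L$, and the last is $(\alpha_l-r_l)$-Hölder with constant $L$. Put
$$s=\Big(\sum_l 1/\alpha_l\Big)^{-1},\qquad s_*=\min(s,1),\qquad e_n(\gamma)=n^{-\gamma/(2\gamma+1)}.$$
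The harmonic mean smoothness is $sd$, and the classical minimax rate is $e_n(s)$. For $u\in[0,\infty)^d$ define
$$w(u)=\min_{\lambda\ge0}\Big\{\lambda+\sum_l(u_l-\lambda/\alpha_l)_+\Big\}.$$

**Definition.** $\gamma_T$ is the largest $\gamma$ such that $W_\gamma=\{u:w(u)\le\gamma\}$ can be covered by $T$ boxes $\{u:u\le v_t\}$ with $|v_t|\le1$.

### Results

**Theorem 1 (fixed number of trees).** Fix $T$. In both models:

(a) For every $f_0\in\mathcal C^\alpha(L)$, the rate is at most $e_n(\gamma_T)$.

(b) For some $f_0\in\mathcal C^\alpha(L)$, it is exactly $e_n(\gamma_T)$.

(c) If $f_0$ is $d$ times continuously differentiable on $[0,1]^d$ and $\partial_1\cdots\partial_df_0\not\equiv0$, the rate is exactly $e_n(\gamma_T)$, with $\gamma_T$ computed for $\alpha=(d,\dots,d)$.

**Theorem 2 (growing number of trees).** In both models, let $f_0\in\mathcal C^\alpha(L)$ and $T_n\le1/e_n(s_*)$. If $T_n\ge(\log n)^{d+1}$, the rate is at most $e_n(s_*)$. If merely $T_n\to\infty$, it is at most $e_n(\gamma)$ for every $\gamma<s_*$.

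The upper bounds are uniform over the class. The choice $T_n=\lceil(\log n)^{d+1}\rceil$ does not depend on $\alpha$. For $d\ge2$, the range $s\le1$ strictly contains the range $\max_l\alpha_l\le2$ of [11].

**Theorem 3 (saturation).** Let $s>1$ and let $f_0\in\mathcal C^\alpha(L)$ be nonconstant.

(a) In (R), for **every** sequence $T_n$ and every $\zeta_n=o(n^{-1/3}/\log n)$, we have $\Pi_n(h\le\zeta_n)\to0$.

(b) In both models, the rate is exactly $n^{-1/3}$ if $(\log n)^{d+1}\le T_n\le n^{1/3}$.

**Proposition 4 (the exponent).**

(a) $\gamma_1=\big(\sum_l1/\min(\alpha_l,1)\big)^{-1}$.

(b) If $T\ge\binom{m+d-2}{d-1}$ for an integer $m\ge1$, then $s_*\,m/(m+d-1)\le\gamma_T\le s_*$.

(c) If some $\alpha_l>1$, then $\gamma_T<s$ for every $T$.

(d) If $s\ge1$ and $d\ge2$, then $1-\gamma_T\asymp T^{-1/(d-1)}$. If moreover $d=2$, then $\gamma_T=T/(T+1)$.

These statements immediately give the following.

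**Corollary 5.** Up to logarithms, BART with a fixed number of trees contracts at the minimax rate on $\mathcal C^\alpha(L)$ if and only if $\max_l\alpha_l\le1$. It does so for some sequence $T_n$ if and only if $\sum_l1/\alpha_l\ge1$.

We also obtain a coverage result. Put
$$\rho_n(f,g)^2=\frac1n\sum_{k=1}^n\min(|f-g|(X_k),1)^2 .$$

**Corollary 6 (credible balls).** In (R), under the assumptions of Theorem 3(b), fix $\beta\in(0,1)$. With probability tending to one, every $\rho_n$-ball of posterior mass at least $\beta$ contains $f_0$ once its radius is multiplied by $(\log n)^C$, and some such ball has radius at most $n^{-1/3}(\log n)^C$.

## 3. The covering exponent

The function $w$ is continuous, nondecreasing and positively homogeneous. Taking $\lambda=0$, and using $\sum_l(u_l-\lambda/\alpha_l)_+\ge(|u|-\lambda/s)_+$, gives
$$s_*|u|\le w(u)\le|u|. \tag{2}$$
The maximum defining $\gamma_T$ is attained, because $W_\gamma=\gamma W_1$ and the corners $v_t$ range over a compact set.

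*Proof of Proposition 4.* Let $\mathbf e_l$ denote the coordinate vectors.

(a) We have $w(x\mathbf e_l)=x\min(\alpha_l,1)$. By monotonicity, the smallest box containing $W_\gamma$ has sides $\gamma/\min(\alpha_l,1)$.

(b) The set $W_\gamma$ contains $\gamma\mathbf e_1$ and $(\gamma/\alpha_l)_l$, so $\gamma_T\le s_*$. For the lower bound put $q=m+d-1$. Take the $\binom{m+d-2}{d-1}$ corners $i/q$, where $i$ is a vector of positive integers with $|i|=q$. If $|u|<m/q$, then $\sum_l(\lfloor qu_l\rfloor+1)\le q$, so $u$ is covered. Take closures and use (2).

(c) Suppose $\alpha_1>1$ and $W_s$ is covered. For small $\epsilon\ge0$, the points $u^\epsilon=((s-\epsilon)/\alpha_l)_l+\epsilon\mathbf e_1$ lie in $W_s$. One box contains $u^\epsilon$ along a sequence $\epsilon\downarrow0$, and hence contains $u^0$. Since $|u^0|=1$, its corner is $u^0$. This contradicts $u^\epsilon_1>u^0_1$.

(d) Here $w(u)=|u|$. Each box meets the simplex $\{|u|=\gamma\}$ inside a reflected copy of that simplex scaled by $(1-\gamma)/\gamma$. Comparing volumes gives $T(1-\gamma_T)^{d-1}\ge\gamma_T^{d-1}$. Combine this with (b). ∎

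## 4. Approximation by forests

For $j\in\mathbb N_0^d$, let $\mathcal G_j$ be the dyadic grid with sides $2^{-j_l}$. It is the partition of a tree with $2^{|j|}$ leaves. Let $E^{(l)}_m$ average in coordinate $l$ over dyadic intervals of length $2^{-m}$, with $E^{(l)}_{-1}=0$. The Haar blocks
$$D_j=\prod_l\big(E^{(l)}_{j_l}-E^{(l)}_{j_l-1}\big)$$
are mutually orthogonal projections in $L^2(\Omega)$. The function $D_jf$ is constant on the cells of $\mathcal G_j$, and $\sum_{j\le k}D_j$ averages over the cells of $\mathcal G_k$.

**Lemma 7.** If $f\in\mathcal C^\alpha(L)$, then $\|D_jf\|_\infty\le C(1+|j|)2^{-w(j)}$. Consequently $f=\sum_jD_jf$ uniformly, and for $A\ge0$,
$$\sum_{w(j)>A}\|D_jf\|_\infty\le C(1+A)^{d+1}2^{-A}. \tag{3}$$

*Proof.* For an integer $i\ge0$, put $k_l(i)=\lceil i/\alpha_l\rceil$. Let $Q_i^{(l)}$ be interpolation of degree $r_l$ in coordinate $l$, at equally spaced interior nodes of each dyadic interval of level $k_l(i)$. These operators are uniformly bounded in supremum norm. Taylor's theorem gives $\|f-Q_i^{(l)}f\|_\infty\le C2^{-i}$. By telescoping, $Q_i=\prod_lQ_i^{(l)}$ satisfies the same bound.

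Hence $f=\sum_{i\ge0}g_i$, where $g_0=Q_0f$, $g_i=Q_if-Q_{i-1}f$ and $\|g_i\|_\infty\le C2^{-i}$. In coordinate $l$, the function $g_i$ is a piecewise polynomial of degree $r_l$ and level $k_l(i)$.

On univariate piecewise polynomials of fixed degree and level $k$, the operator $E_m-E_{m-1}$ has norm at most $C2^{-(m-k)_+}$. This is trivial for $m\le k$. For $m>k$ it follows from Markov's inequality $\|P'\|_\infty\le C2^k\|P\|_\infty$ on each piece. Applying the operator in one coordinate preserves the polynomial structure in the others. Therefore
$$\|D_jg_i\|_\infty\le C\,2^{-i-\sum_l(j_l-i/\alpha_l)_+}\le C\min(2^{-w(j)},2^{-i}).$$
Sum the first bound over $i\le|j|$ and the second over $i>|j|$, and use (2). This proves the first claim. By (2), at most $C(1+A)^d$ indices have $w(j)\le A+1$, which gives (3). The series converges to $f$ by uniform continuity. ∎

Fix $\kappa>0$, taking $\kappa=1$ in (R). An *admissible forest* for $f$ is a list $g_1,\dots,g_T$ in which each $g_t$ is constant on the cells of some dyadic grid, $\int g_t=\int f$, and $\|g_t-f\|_\infty\le\kappa/2$. Its *size* is the total number of cells. Its *error* is $\|f-T^{-1}\sum_tg_t\|_\infty$. In (D), each $g_t$ is thus a density bounded below by $\kappa/2$.

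**Lemma 8.** Let $f\in\mathcal C^\alpha(L)$, and let $J\ge1$ be an integer.

(a) Fix $m$. For $T\ge m$ there is an admissible forest of size at most $CT2^J$ and error at most $CJ^{d+1}2^{-\gamma_mJ}$.

(b) For $T\ge2(J+1)^d$ there is one of size at most $CJ^{d+1}(2^J+T2^{(1-s_*)J})$ and error at most $CJ^{d+1}2^{-s_*J}$.

The constants do not depend on $T$ or $J$.

*Proof.* Call $j$ *fine* if $\max_lj_l>J_0$. Let $b$ be the sum of the blocks $D_jf$ that are not fine, and let $\eta=\sum_{j\text{ fine}}\|D_jf\|_\infty$. Then $\|b-f\|_\infty\le\eta$, and fine blocks have integral zero. By Lemma 7, a large constant $J_0$ makes $\eta$ as small as we wish.

(a) Let $v_1,\dots,v_m$ be optimal corners. Assign each fine $j$ with $w(j)\le\gamma_mJ$ to one $i$ with $j\le Jv_i$. Let $R_i$ be the sum of the blocks assigned to $i$. It is constant on a grid with at most $2^J$ cells.

Put $q=\lfloor T/m\rfloor$. For each $i$ take $q$ trees equal to $b+(T/q)R_i$, and let the remaining trees equal $b$. Each tree has at most $2^{dJ_0+J}$ cells and is within $(2m+1)\eta\le\kappa/2$ of $f$. Their average is $b+\sum_iR_i$, so (3) bounds the error.

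(b) For each fine $j$ with $|j|\le J$ and $D_jf\ne0$, take $q_j=\lceil4T\|D_jf\|_\infty/\kappa\rceil$ trees equal to $b+(T/q_j)D_jf$. If $\eta\le\kappa/8$, then $\sum_jq_j\le(J+1)^d+T/2\le T$. Let the remaining trees equal $b$.

Each tree is within $\eta+\kappa/4$ of $f$. The size is at most $2^{dJ_0}(T+\sum_jq_j2^{|j|})$. Lemma 7 and (2) give both stated bounds. ∎

## 5. What $T$ trees cannot approximate

We now show that no choice of partitions improves the exponent in Lemma 8(a).

For $x,y\in\Omega$ and $S\subseteq\{1,\dots,d\}$, let $z^S$ have coordinates $x_l$ for $l\in S$ and $y_l$ otherwise. Define the mixed difference
$$\square f(x,y)=\sum_S(-1)^{|S|}f(z^S).$$
Let $\nu_j$ be the law of two independent uniform points in the same uniformly chosen cell of $\mathcal G_j$. Call $f$ *nondegenerate* if for each $a>0$ there is $b$ such that, for all large integers $J$ and all $|j|\le J$,
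$$\nu_j\big(|\square f|\le J^{-b}2^{-w(j)}\big)\le J^{-a}. \tag{4}$$

**Lemma 9.** Fix $T$ and a nondegenerate $f$. There is $C$ such that the following holds for large $K$. If $g=\sum_{t=1}^Tg_t$, and each $g_t$ is constant on the cells of a partition into at most $K$ boxes, then
$$|g-f|>K^{-\gamma_T}(\log K)^{-C}$$
on a set of measure at least $1/4$.

*Proof.* Suppose $|g-f|\le\zeta$ outside a set of measure less than $1/4$. We bound $\zeta$ from below.

Let $R_t(x)$ be the box of partition $t$ containing $x$, with side lengths $\ell_{t,l}(x)$. Put $\eta=1/(16dT)$. Call $x$ *good* if:

- $|g-f|(x)\le\zeta$;
- every $R_t(x)$ has volume at least $1/(8TK)$;
- for all $t,l$, the coordinate $x_l$ is farther than $\eta\ell_{t,l}(x)$ from both ends of side $l$ of $R_t(x)$.

The last two conditions each fail on measure at most $1/8$. So the good points have measure at least $1/2$.

For good $x$ put $v_{t,l}(x)=\lceil-\log_2(\eta\ell_{t,l}(x))\rceil$. Moving $x$ by at most $2^{-v_{t,l}(x)}$ in direction $l$ does not leave $R_t(x)$. Also $|v_t(x)|\le J$, for an integer $J=\log_2K+O(1)$. By pigeonhole, the array $(v_{t,l})$ is constant on a set $A$ of good points of measure
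$$\delta\ge\tfrac12(J+1)^{-dT}.$$

By maximality of $\gamma_T$, the boxes with corners $v_t/J$ do not cover $W_{\gamma_T+1/J}$. Multiply an uncovered point by $J$ and round down. This gives $j\in\mathbb N_0^d$ with $w(j)\le\gamma_TJ+1$ such that each $t$ has a coordinate $l(t)$ with $j_{l(t)}\ge v_{t,l(t)}$. By (2) and $\gamma_T\le s_*$, we have $|j|\le2J$.

Apply Cauchy–Schwarz once per coordinate within each cell of $\mathcal G_j$, and then Jensen's inequality across cells. This is the standard box-norm inequality, and it gives
$$\nu_j\big(z^S\in A\text{ for all }S\big)\ge\delta^{2^d}.$$
By (4) with $a>dT2^d$, some such pair $(x,y)$ also satisfies $|\square f(x,y)|>(2J)^{-b}2^{-w(j)}$.

For each $t$, pair off the vertices $z^S$ along direction $l(t)$. Paired vertices lie in $A$ and are within $2^{-v_{t,l(t)}}$ of each other, so they lie in the same box of partition $t$. Thus $\square g_t(x,y)=0$ for every $t$. It follows that
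$$2^d\zeta\ge|\square(f-g)(x,y)|=|\square f(x,y)|\ge cJ^{-b}K^{-\gamma_T}.\qquad∎$$

**Lemma 10.**

(a) Suppose $w(u)=|u|$, $f$ is $d$ times continuously differentiable, and $|\partial_1\cdots\partial_df|\ge c$ on $\Omega$. Then $f$ is nondegenerate.

(b) For every $\alpha$, the class $\mathcal C^\alpha(L)$ contains a nondegenerate density bounded below by $\kappa$.

*Proof.* (a) We have $|\square f|\ge c\prod_l|x_l-y_l|$, and $\nu_j(|x_l-y_l|\le\eta2^{-j_l})\le2\eta$. Take $\eta=J^{-a}/(2d)$.

(b) Let $\xi_i$ be independent and uniform on $[-1,1]$, and set
$$F(x)=\sum_{i\ge1}\xi_i\,i^{-2}2^{-i}\prod_l\cos\big(2\pi2^{k_l(i)}x_l\big).$$
The $i$th term has integral zero and Hölder norm at most $Ci^{-2}$. So $1+cF$ is a density in the required class for small $c$. We show that $F$ is almost surely nondegenerate.

In one dimension, under $\nu_m$, the densities of $x+y$ and $x-y$ are at most $1$ and $2^m$ respectively. Hence
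$$|\cos2\pi x-\cos2\pi y|=2|\sin\pi(x+y)|\,|\sin\pi(x-y)|\ge\eta^22^{-m}$$
outside probability $C\eta$. Multiplication by $2^k$ modulo 1 maps $\nu_m$ to $\nu_{(m-k)_+}$.

Given $|j|\le J$, let $\lambda$ attain $w(j)$ and put $i=\lfloor\lambda\rfloor+1\le J+1$. Then $i+\sum_l(j_l-k_l(i))_+\le w(j)+1$. So, outside $\nu_j$-probability $C\eta$, the coefficient of $\xi_i$ in $\square F$ has modulus at least $\eta^{2d}(J+1)^{-2}2^{-w(j)-1}$. Conditioning on $(x,y)$ and the other $\xi$'s gives
$$\mathbb E_\xi\,\nu_j\big(|\square F|\le\eta^{2d+1}(J+1)^{-2}2^{-w(j)-1}\big)\le C\eta .$$
Take $\eta=J^{-a-d-2}$. By Markov's inequality and a union bound over $j$, (4) fails at $J$ with probability $O(J^{-2})$, for a suitable $b$. Apply Borel–Cantelli for each integer $a$. ∎

## 6. Proofs of Theorems 1 and 2

We use the method of Ghosal, Ghosh and van der Vaart [19]. Let $\mathcal L_\theta$ be the likelihood ratio of the sample against the truth, and let $Z_n=\int\mathcal L_\theta\,d\Pi$.

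If $\mathrm{KL}(p_0,p_\theta)\le\delta^2$ on a set $U$ and $n\delta^2\ge1$, then
$$Z_n\ge\Pi(U)\,e^{-n\delta^2\log n}\quad\text{with probability at least }1-2/\log n. \tag{5}$$
Indeed, let $V=-\int\log\mathcal L_\theta\,d\Pi(\theta\mid U)$. Jensen's inequality gives $Z_n\ge\Pi(U)e^{-V}$ and $\mathbb Ee^{-V}\le1$. Also $\mathbb EV\le n\delta^2$. So $\mathbb EV_+\le n\delta^2+1$, and Markov's inequality applies.

We also use $\mathbb E\int_U\mathcal L_\theta\,d\Pi\le\Pi(U)$. It shows that a set has vanishing posterior mass if its prior mass is negligible compared with a high-probability lower bound on $Z_n$.

**Proposition 11.** Let $n^{-1/2}\le\varepsilon\le n^{-c}$. Suppose $f_0\in\mathcal C^\alpha(L)$ has an admissible forest with $T$ trees, error at most $\varepsilon$ and size $N\le n\varepsilon^2$. Put $K_n=n\varepsilon^2(\log n)^3$. Then in both models
$$\Pi_n\big(h\le\varepsilon(\log n)^3,\ K\le K_n\big)\to1 .$$

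*Proof.* **Prior mass.** The target trees have depth at most $\log_2n$. The prior reproduces their shapes and split coordinates with probability at least $e^{-CN\log n}$.

In (D), the target mass fractions lie in $[c,1-c]$. Require each Beta variable to be within $n^{-2}$ of its target. Then $\|f-f_0\|_\infty\le2\varepsilon$ and $f\ge\kappa/4$, so $\mathrm{KL}\le\int(f-f_0)^2/f\le C\varepsilon^2$.

In (R), require each relative cut position to be within $n^{-3}$ of $1/2$. Require each leaf value to be within $n^{-2}$ of the corresponding value of $g_t/T$, and $|\sigma-\sigma_0|\le1/n$. Each cut then moves by at most $n^{-3}\log_2n$. A point changes leaf only if it lies between the two versions of some cut, and such points have measure at most $1/n$. Elsewhere $|f-f_0|\le2\varepsilon$, and everywhere $|f|\le C$. Again $\mathrm{KL}\le C\varepsilon^2$.

There are $O(N)$ independent requirements, each of probability at least $n^{-C}$. By (5), $Z_n\ge e^{-Cn\varepsilon^2\log n}$ with probability tending to one.

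**Sieve.** Beyond a fixed depth, a tree is dominated by subcritical binary branching processes. Its number of leaves therefore has an exponential moment, and
$$\Pi(K>K_n)\le e^{CT-cK_n}.$$
Here $T\le N=o(K_n)$. In (R), impose also that leaf values lie in $[-n,n]$ and $\sigma\in[1/n,e^n]$. This removes further prior mass at most $Ce^{-cn}$. The resulting sieve has posterior mass tending to one.

**Entropy.** There are at most $(d+1)^{2K_n+1}$ forest shapes with labelled split coordinates. Each has at most $2K_n+1$ real parameters. These are mass fractions in (D), and relative cut positions, leaf values and $\log\sigma$ in (R). Round them to mesh $\eta=n^{-4}$.

In (D), this changes $f$ by at most $2K_n\eta$ in $L^1$. In (R), each cut moves by at most $K_n\eta$, so $f$ changes by at most $T\eta$ outside a set of measure $K_n^2\eta$. In either case the Hellinger change is $O(1/n)$. The sieve thus has an $O(1/n)$-net of cardinality $e^{CK_n\log n}$.

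**Tests.** The truth can be tested against a Hellinger ball of radius $r/4$, centred at distance at least $r/2$, with both errors at most $e^{-cnr^2}$ [19, Section 7]. Take $r=\varepsilon(\log n)^3$, and take the maximum of these tests over the net points at distance at least $r/2$. Since $nr^2\gg K_n\log n$, its type I error vanishes. Its type II error on the part of the sieve with $h>r$ is negligible compared with the lower bound on $Z_n$. ∎

*Proof of Theorem 1(a) and Theorem 2.* Given $\gamma\in(0,1]$, choose $J$ with $2^J\asymp n^{1/(2\gamma+1)}$, and put $\varepsilon=e_n(\gamma)(\log n)^{d+2}$.

If $m\le T\le(\log n)^{d+1}$, Lemma 8(a) verifies the hypothesis of Proposition 11 with $\gamma=\gamma_m$. This proves Theorem 1(a).

If $(\log n)^{d+1}\le T\le1/e_n(s_*)$, take $\gamma=s_*$. Then $2(J+1)^d\le T\le C2^{s_*J}$ for large $n$, so Lemma 8(b) verifies the hypothesis. The two cases together, with $\gamma_m\to s_*$, prove Theorem 2. ∎

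*Proof of Theorem 1(b) and (c).* The preceding proof also gives $K\le n^{1/(2\gamma_T+1)}(\log n)^C$ with posterior probability tending to one. If $f_0$ is nondegenerate, Lemma 9 and (1) show that every such forest has $h\ge e_n(\gamma_T)(\log n)^{-C}$.

For (b), use Lemma 10(b). For (c), restrict $f_0$ and the forest to a cube on which $|\partial_1\cdots\partial_df_0|\ge c$, rescale, and use Lemma 10(a). ∎

## 7. Saturation

Let $s>1$ and let $f_0$ be nonconstant. Every $\alpha_l$ exceeds 1, so each partial derivative is a uniform limit of difference quotients and is continuous. After relabelling coordinates, $|\partial_1f_0|\ge c$ on some box $B$.

For a large integer $M$, put $I_i=[(i-1)/M,i/M)$ and call $\{x:x_1\in I_i\}$ *slab $i$*. For $x$ in slab $i$, let $\Lambda(x)$ be the number of trees whose leaf containing $x$ has its lower $x_1$-endpoint in $I_i$. Let $B_M$ be the part of $B$ in those slabs for which $I_i$ lies inside the first side of $B$. Then $\operatorname{vol}B_M\ge\operatorname{vol}B/2$.

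**Lemma 12.** For every forest, $\operatorname{vol}\{x\in B_M:\Lambda(x)=0\}\le C(Mh)^{2/3}$.

*Proof.* Fix a slab and the coordinates $x_2,\dots,x_d$. On the resulting segment of $B_M$, the set $\{\Lambda=0\}$ is an initial interval on which $f$ is constant. If it has length $\ell$, the integral of $\min(|f-f_0|,1)^2$ over it is at least $c\ell^3$. By (1) and Jensen's inequality,
$$h^2\ge c\sum_i\int\ell^3\ge cM^{-2}\Big(\sum_i\int\ell\Big)^3,$$
where the integrals are over $x_2,\dots,x_d$. ∎

*Proof of Theorem 3(b).* Each leaf contributes to $\Lambda$ in only one slab, so $\int\Lambda\le K/M$. Taking $M$ to be a large constant multiple of $K$ in Lemma 12 gives $h\ge c/K$. The proof of Theorem 2 gives $K\le n^{1/3}(\log n)^C$ with posterior probability tending to one, together with the upper bound on $h$. ∎

Counting leaves does not suffice when $T$ is large. We show instead that any BART forest able to fit $f_0$ leaves substantial posterior uncertainty. For the rest of this section we work in (R).

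### From population averages to sample averages

**Lemma 13.** Let $U\subseteq\{h\le\zeta\}$ be nonrandom. Let $\ell_\theta:\Omega\to[0,1]$ satisfy $\mathbb E\ell_\theta(X)\le\delta$ for $\theta\in U$. Then
$$\mathbb E\int_U\frac1n\sum_{k=1}^n\ell_\theta(X_k)\,d\Pi_n\le2\delta+2\zeta^2 .$$

*Proof.* We may assume $\Pi(U)>0$, and by symmetry it suffices to treat $k=n$. Let $\Pi'$ be the posterior from the first $n-1$ observations, under the same prior, conditioned on $U$. For $z=(x,y)$ put
$$\bar p(z)=\int p_\theta(z)\,d\Pi',\qquad u(z)=\frac{\int\ell_\theta(x)p_\theta(z)\,d\Pi'}{\bar p(z)}\in[0,1].$$
Bayes' rule gives $\int_U\ell_\theta(X_n)\,d\Pi_n\le u(X_n,Y_n)$. Moreover
$$\int up_0\le2\int u\bar p+2\int(\sqrt{p_0}-\sqrt{\bar p})^2\le2\delta+2\zeta^2,$$
by convexity of the squared Hellinger distance. ∎

### The marginal likelihood with many trees

**Lemma 14.** If $T>n^{2/3}$, then $Z_n\ge e^{-o(T)}$ with probability tending to one.

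*Proof.* Apply Lemma 8(b) with $m=\lfloor n^{1/3}\rfloor$ trees and $2^J\asymp n^{1/3}$. The size is $N\le n^{1/3}(\log n)^C$. Constrain $\sigma$ and the first $m$ trees as in Proposition 11, with target leaf values $g_t/m$. Their sum is then within $n^{-1/3}(\log n)^C$ of $f_0$ in $L^2$. This event has prior probability at least
$$\exp(-CN\log n-CNT/m^2)=e^{-o(T)}.$$

Let $g$ be the sum of the other trees. With probability at least $1/2$ they have at most $CT$ leaves. Condition on such partitions. Then $g$ is centred Gaussian and $\mathbb E\|g\|_2^2\le\tau^2$.

For any box $R$, we have $\|D_j1_R\|_2^2\le4^d2^{-|j|}$. Indeed, each univariate factor is bounded by 1 and supported on at most two intervals of length $2^{1-j_l}$. Let $P=\sum_{|j|\le J'}D_j$, with $2^{J'}\asymp n^{1/2}$. Then
$$\operatorname{rank}P\le n^{1/2}(\log n)^C,\qquad\mathbb E\|g-Pg\|_2^2\le n^{-1/2}(\log n)^C .$$
So $\|g-Pg\|_2\le n^{-1/5}$ with probability at least $1/2$. Each coefficient of $Pg$ in an orthonormal basis lies in $[-1/n,1/n]$ with probability at least $c/n$.

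Symmetric convex events are positively correlated under a centred Gaussian law [20]. Hence $\|g\|_2\le2n^{-1/5}$ with probability at least $\exp(-n^{1/2}(\log n)^C)=e^{-o(T)}$. We have found a set of prior mass $e^{-o(T)}$ on which $\mathrm{KL}\le Cn^{-2/5}$. Apply (5), noting that $n^{3/5}\log n=o(T)$. ∎

### Posterior spread

**Proposition 15.** Let $T_n$ be arbitrary, $n^{1/4}\le M\le n^{1/3}$ and $M\zeta\to0$. Put $r=c\sqrt{M/n}/\log n$ with $c$ small. Then
$$\sup_g\ \Pi_n\big(h\le\zeta,\ \rho_n(f,g)\le r\big)\to0,$$
where the supremum is over all functions $g$.

*Proof.* **Step 1: a determinant inequality.** Let $\Phi$ be the $n\times K$ matrix with entries $1\{X_k\in R\}$, where $R$ runs over all leaves. Put $a=\tau^2/(T\sigma^2)$. We claim
$$\Delta:=\log\det(I+a\Phi\Phi^\top)\ge\sum_{i=1}^M\log\Big(1+a\sum_{X_k\in\text{slab }i}\Lambda(X_k)\Big). \tag{6}$$

The determinant equals $\det(I+a\Phi^\top\Phi)$. This is the Gram determinant of the columns of the matrix formed by stacking $\sqrt a\,\Phi$ on $I_K$. Put a leaf in group $i$ if its lower $x_1$-endpoint lies in $I_i$. The Gram determinant is the product over $i$ of the Gram determinants of group $i$, after subtracting from each column its projection on the span of the groups $i'>i$.

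Those later columns vanish on the data rows in slab $i$ and on the identity rows of group $i$. The subtraction therefore leaves these rows unchanged. Discarding all other rows can only decrease a Gram matrix. So the $i$th factor is at least
$$\det(I+a\Phi_i^\top\Phi_i)\ge1+a\operatorname{tr}(\Phi_i^\top\Phi_i),$$
where $\Phi_i$ has the rows of slab $i$ and the columns of group $i$. This trace is the inner sum in (6), which proves the claim.

**Step 2: $\Pi_n(h\le\zeta,\ \Delta<cM)\to0$.** On $\{h\le\zeta\}$ we have $\sigma\in[\sigma_0/2,2\sigma_0]$, so $a\asymp1/T$. With probability tending to one, each left or right half of a slab contains between $cn/M$ and $Cn/M$ design points, and $B_M$ contains at least $cn$. Passing to subsequences, we treat two cases.

*Case $T\le n^{2/3}$.* Apply Lemma 13 to $\ell_\theta(x)=1\{x\in B_M,\ \Lambda(x)=0\}$. Its mean is $o(1)$ on $\{h\le\zeta\}$, by Lemma 12. So, except on a part of $\{h\le\zeta\}$ of vanishing posterior mass, at least $cn$ design points have $\Lambda\ge1$. Since each slab holds at most $Cn/M$ points, at least $cM$ slabs each contain $cn/M$ such points. As $an/M\ge c$, (6) gives $\Delta\ge cM$.

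*Case $T>n^{2/3}$.* Let $N_i$ count the trees whose root is cut along coordinate 1 in the left half of $I_i$. Under the prior, the sum of $N_i$ over any $\lceil M/2\rceil$ indices is binomial with mean at least $\pi_0T/(4d)$. By Chernoff's bound, all these sums are at least $\pi_0T/(8d)$, outside prior probability $2^Me^{-cT}$. Since $M=o(T)$, Lemma 14 shows that the exceptional set has vanishing posterior mass.

Outside that set, at least $M/2$ slabs have $N_i\ge cT/M$. Every point in the right half of slab $i$ has $\Lambda\ge N_i$. So at least $M/2$ terms in (6) are at least $\log(1+cn/M^2)$, and again $\Delta\ge cM$.

**Step 3: the conditional Gaussian posterior.** Fix partitions and $\sigma\in[\sigma_0/2,2\sigma_0]$ with $\Delta\ge cM$. Given these and the data, $(f(X_k))_{k\le n}$ is Gaussian. Its covariance $\Sigma$ has eigenvalues $\sigma^2\lambda/(1+\lambda)$, where $\lambda$ runs over the eigenvalues of $a\Phi\Phi^\top$.

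Each row of $\Phi$ has $T$ ones, so $\lambda\le aTn\le Cn$. Using $\log(1+\lambda)\le(1+\log(1+\lambda))\,\lambda/(1+\lambda)$, we get
$$\operatorname{tr}\Sigma\ge cM/\log n,\qquad\|\Sigma\|\le C .$$

Let $f,f'$ be independent draws from this conditional posterior, and let $G\sim N(0,2\Sigma)$ be their difference at the design points. Then $\|G\|_2^2$ has mean $2\operatorname{tr}\Sigma$ and variance $8\operatorname{tr}\Sigma^2\le C\operatorname{tr}\Sigma$. So, with probability tending uniformly to one, $\|G\|_2^2\ge\operatorname{tr}\Sigma$ and $\max_kG_k^2\le C\log n$. On this event,
$$n\rho_n(f,f')^2\ge cM/(\log n)^2,$$
which gives $\rho_n(f,f')>2r$ if the constant in $r$ is small.

If a ball of radius $r$ has conditional mass $q$, then $q^2\le\mathbb P(\rho_n(f,f')\le2r)=o(1)$. This bound is uniform in the centre, the partitions and $\sigma$. Integrate it and use Step 2. ∎

Lemma 13 with $\ell_\theta=\min(|f-f_0|,1)^2$, together with (1) and Markov's inequality, gives for every $r'>0$
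$$\mathbb E\,\Pi_n\big(h\le\zeta,\ \rho_n(f,f_0)>r'\big)\le C\zeta^2/r'^2. \tag{7}$$

*Proof of Theorem 3(a).* Take $M=\lfloor n^{1/3}\rfloor$. Then $M\zeta_n\to0$ and $r\asymp n^{-1/3}/\log n$, so $\zeta_n=o(r)$. Apply Proposition 15 with $g=f_0$, and (7) with $r'=r$. The two events cover $\{h\le\zeta_n\}$. ∎

*Proof of Corollary 6.* By Theorem 2, $\Pi_n(h\le\zeta)\to1$ for some $\zeta=n^{-1/3}(\log n)^C$. By (7), the $\rho_n$-ball of radius $\zeta\log n$ about $f_0$ has posterior mass tending to one. This proves the existence claim.

Apply Proposition 15 with $M=\lfloor1/(\zeta\log n)\rfloor$. With probability tending to one, every ball of mass at least $\beta$ has radius $R\ge n^{-1/3}(\log n)^{-C}$. It also meets the ball about $f_0$. Its centre is therefore within $R+\zeta\log n\le R(\log n)^{C}$ of $f_0$. ∎
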